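\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\supp}{\mathop{\rm supp}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\mdiv}{\mathrm{div}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\bd}{\partial\Omega}
\newcommand{\cl}{\overline{\Omega}}

\begin{document}

\title[Finitely many voltage patterns]{The Calder\'on problem for the $p$-Laplacian: finitely many voltage patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $p \neq 2$ the conductivity in the weighted $p$-Laplace equation is determined by the restriction of the Dirichlet-to-Neumann map to a finite dimensional space of voltages. In the plane, the linear combinations of two fixed voltage patterns determine every Lipschitz conductivity. In higher dimensions, finitely many patterns suffice for each bounded set of smooth conductivities, and two suffice near any given one. For the nondegenerate version of the equation, the multiples of a single pattern determine every Lipschitz conductivity in every dimension. The proofs use the failure of the mean value property for $p$-harmonic functions, discovered by Wolff, to extract the whole linearized Dirichlet-to-Neumann map from measurements along one line.
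\end{abstract}

\maketitle

\section{Introduction} \label{section_introduction}

The subject of this article is the amount of boundary data needed to determine the coefficient of a nonlinear elliptic equation. In the linear inverse problem of Calder\'on \cite{C}, one applies voltages on the boundary of a body, records the resulting currents, and tries to find the conductivity inside. The general uniqueness theorems for this problem, such as \cite{SU}, \cite{AP}, \cite{CR}, use an infinite dimensional space of voltages. An actual device has finitely many voltage patterns, although it can apply any linear combination of them. For a linear equation the combinations add nothing, and uniqueness with finitely many patterns has been proved for conductivities in finite dimensional families \cite{AlSa}, \cite{Ha}. We will see that the situation is different when the superposition principle fails.

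Throughout, $\Omega \subseteq \mR^n$, $n \geq 2$, is a bounded connected open set with $C^\infty$ boundary, all functions are real valued, and
$$
1 < p < \infty, \qquad p \neq 2.
$$
For a positive conductivity $\gamma$, consider the Dirichlet problem
\begin{equation} \label{dirichlet}
\left\{ \begin{array}{rll}
\mdiv(\gamma(x) \abs{\nabla u}^{p-2} \nabla u) &\!\!\!= 0 & \quad \text{in } \Omega, \\
u &\!\!\!= f & \quad \text{on } \bd.
\end{array} \right.
\end{equation}
The Dirichlet-to-Neumann map (DN map) sends $f$ to the current
$$
\Lambda_\gamma(f) = \gamma \abs{\nabla u}^{p-2} \nabla u \cdot \nu|_{\bd},
$$
understood weakly as in Appendix \ref{section_appendix}. The inverse problem for this map was introduced by Salo and Zhong \cite{SZ}. They recovered $\gamma|_{\bd}$ and asked what can be said in the interior. The progress since then includes the following.

\begin{enumerate}
\item[1.] {\bf Boundary derivatives and inclusions.} The gradient of $\gamma$ on the boundary is determined \cite{Br}, and so is the convex hull of an inclusion \cite{BKS}.
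\item[2.] {\bf Ordered conductivities.} Interior uniqueness under a monotonicity assumption was studied in \cite{GKS}.
\item[3.] {\bf The plane.} Smooth conductivities are determined when $n = 2$, by C\^arstea and Feizmohammadi \cite{CF}.
\item[4.] {\bf Higher dimensions.} After the partial results \cite{CF}, \cite{LL}, uniqueness for all smooth conductivities was proved by Qiu, Xu, Zhao and Zhou \cite{QXZZ}, who report that Colbrook obtained it independently. Their proof builds on the solution of the smooth anisotropic Calder\'on problem in \cite{OAI}.
\end{enumerate}
The uniqueness theorems in 3 and 4 use voltages that vary in infinitely many independent directions. We prove that finitely many directions are enough.

One of our voltage patterns will be a generic H\"older continuous function. Fix an exponent $\alpha$ with $1-1/p < \alpha < 1$. If $\Gamma \subseteq \bd$ is nonempty and open, let $X(\Gamma)$ be the closure of $C^\infty_c(\Gamma)$ in $C^\alpha(\bd)$. Its elements are voltages of finite energy. In Section \ref{section_linearized} we define a dense $G_\delta$ set
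$$
\mathcal{G}(\Gamma) \subseteq X(\Gamma)
$$
which depends only on $\Omega$, $\Gamma$, $p$ and $\alpha$, and which contains explicit lacunary series. Our first theorem says that in the plane two patterns, chosen once and for all, determine every Lipschitz conductivity.

\begin{thm} \label{thm_plane}
Let $\Omega \subseteq \mR^2$ be simply connected. Let $f \in C^\infty(\bd)$ have exactly two critical points on $\bd$, and let $g \in \mathcal{G}(\bd)$. If $\gamma_1, \gamma_2$ are positive Lipschitz functions on $\cl$ and
$$
\Lambda_{\gamma_1}(f + \eps g) = \Lambda_{\gamma_2}(f + \eps g) \quad \text{for all small } \eps \geq 0,
$$
then $\gamma_1 = \gamma_2$ in $\Omega$.
\end{thm}

In higher dimensions the number of patterns depends on a priori bounds.

\begin{thm} \label{thm_higher}
Let $n \geq 3$, and let $\mathcal{K} \subseteq C^\infty(\cl)$ be bounded in every $C^k(\cl)$ and bounded below by a positive constant. There is a finite dimensional linear space $V \subseteq C^\alpha(\bd)$ such that for $\gamma_1, \gamma_2 \in \mathcal{K}$,
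$$
\Lambda_{\gamma_1}|_V = \Lambda_{\gamma_2}|_V \quad \Longrightarrow \quad \gamma_1 = \gamma_2 \text{ in } \Omega.
$$
One may take $V = V_N + \mR g$ for any large $N$, where $g \in \mathcal{G}(\bd)$ and $(V_N)$ is any increasing sequence of finite dimensional spaces whose union is dense in $C^\infty(\bd)$.
\end{thm}

The additional patterns serve only to find a solution without critical points. Once such a solution is available, two patterns suffice and the currents may be recorded on a small set.

\begin{thm} \label{thm_two}
Let $n \geq 3$, let $\Gamma \subseteq \bd$ be nonempty and open, and let $g \in \mathcal{G}(\Gamma)$. Let $\gamma_1, \gamma_2 \in C^\infty(\cl)$ be positive, and let $f \in C^\infty(\bd)$ be such that the two solutions of \eqref{dirichlet} have no critical points in $\cl$. If $\Lambda_{\gamma_1}(f + \eps g) = \Lambda_{\gamma_2}(f + \eps g)$ on $\Gamma$ for all small $\eps \geq 0$, then $\gamma_1 = \gamma_2$ in $\Omega$.
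\end{thm}

Every positive smooth conductivity has a $C^1$ neighborhood on which one fixed $f$ satisfies this hypothesis (see the proof of Theorem \ref{thm_higher}). Near a constant conductivity one can take $f = x_1$.

Critical points cause no trouble for the nondegenerate equation
\begin{equation} \label{equation_kappa}
\mdiv\big(\gamma(x) (\kappa^2 + \abs{\nabla u}^2)^{\frac{p-2}{2}} \nabla u\big) = 0,
\end{equation}
where $\kappa > 0$ is a constant. Denote its DN map by $\Lambda^\kappa_\gamma$. Here a single pattern is enough, in every dimension and without a priori bounds.

\begin{thm} \label{thm_kappa}
Let $n \geq 2$, $\kappa > 0$ and $g \in \mathcal{G}(\bd)$. If $\gamma_1, \gamma_2$ are positive Lipschitz functions on $\cl$ and $\Lambda^\kappa_{\gamma_1}(\eps g) = \Lambda^\kappa_{\gamma_2}(\eps g)$ for all small $\eps \geq 0$, then $\gamma_1 = \gamma_2$ in $\Omega$.

If $n \geq 3$ and the conductivities are smooth, it is enough that $g \in \mathcal{G}(\Gamma)$ and that the currents agree on $\Gamma$, for some nonempty open $\Gamma \subseteq \bd$.
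\end{thm}

All four theorems come from Proposition \ref{prop_main}, which is the main new result of the paper. It states that the values of the DN map on the line $f + \mR g$ determine the derivative of the DN map at $f$ in \emph{every} direction. The statement holds for H\"older continuous conductivities, and the proof gives a formula for the derivative.

Let us explain how one line can carry so much information. Wolff \cite{W} (for $p > 2$) and Lewis \cite{Le} (for $p < 2$) found a periodic function $P$ with mean value $1$ whose bounded $p$-harmonic extension to a half-plane tends to $0$ at infinity. No such function exists when $p = 2$. We add to the voltage $f$ an oscillation $th\,\chi(x) P(e \cdot x/h)$ with short wavelength $h$. If $t$ is small, the oscillation is governed by the linearized equation, and from a distance it looks like its average $th\,\chi$. If $t$ is large, it is governed by the $p$-Laplace equation, and from a distance it looks like zero. Thus the test function $\chi$ is switched off as the amplitude passes a threshold. The pattern $g$ contains infinitely many such oscillations, with widely separated thresholds. Near one threshold, the coarser oscillations contribute a polynomial in $\eps$ up to a negligible error, and the finer ones are negligible altogether. Removing the polynomial leaves the linearized response to $\chi$.

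Several ingredients are borrowed. Oscillating voltages built from $p$-harmonic functions of Wolff were used for boundary determination in \cite{SZ}, and boundary layer limits for nonlinear equations are studied in \cite{FZ}. Linearization at a solution without critical points, and the removal of the resulting change of variables, are due to \cite{CF} and \cite{LL}. The idea of packing many experiments into one irregular source is known for linear evolution equations \cite{CY}, \cite{HLO}, where the experiments are separated by means of the time variable. Here they are separated by the nonlinearity. A reduction in the opposite sense, with all voltages but with the current measured at one point, is given for semilinear equations in \cite{ST}.

The results have limitations. We do not settle uniqueness for \eqref{dirichlet} with nonsmooth conductivities when $n \geq 3$, which we regard as the main open problem in this area. We do not know whether $V$ in Theorem \ref{thm_higher} can be chosen independently of $\mathcal{K}$, or whether $g$ can be smooth, and we prove no stability estimate. Theorems \ref{thm_higher} and \ref{thm_two} and the last part of Theorem \ref{thm_kappa} rely on the recent preprint \cite{OAI}, and Theorem \ref{thm_higher} also on \cite{QXZZ}. The other results do not use them.

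The paper is arranged as follows. Section \ref{section_oscillating} studies the response to one oscillation at small and at large amplitude. In Section \ref{section_linearized} we define $\mathcal{G}(\Gamma)$ and recover the linearized DN map, and in Section \ref{section_interior} we prove the theorems. Standard facts on the forward problem are collected in an appendix.

\subsection*{Notation}

We treat \eqref{dirichlet} and \eqref{equation_kappa} together. Let $\kappa \geq 0$ and
$$
J(\xi) = J_\kappa(\xi) = (\kappa^2 + \abs{\xi}^2)^{\frac{p-2}{2}} \xi.
$$
The solution of $\mdiv(\gamma J(\nabla u)) = 0$ with boundary values $F$ is denoted by $u_F$, and the DN map by $\Lambda$ or $\Lambda_\gamma$. We call $f \in C^\infty(\bd)$ \emph{regular} for $\gamma$ if $\kappa + \abs{\nabla u_f} > 0$ on $\cl$. The outer unit normal is $\nu$. We write $a \lesssim b$ if $a \leq Cb$ with $C$ independent of the asymptotic parameters, and $a \sim b$ if $a \lesssim b \lesssim a$.

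\section{Oscillating boundary values} \label{section_oscillating}

We begin with the special solution on which everything rests.

\begin{lemma} \label{lemma_wolff}
There is a bounded continuous function $\Phi(s,r)$ on $\{r \geq 0\} \subseteq \mR^2$ which is $p$-harmonic for $r > 0$, has period $1$ in $s$, and satisfies $\sup_s \abs{\Phi(s,r)} \to 0$ as $r \to \infty$. Its boundary value $P(s) = \Phi(s,0)$ is $C^\infty$, and
$$
\int_0^1 P(s) \,ds = 1.
$$
\end{lemma}
\begin{proof}
Wolff \cite{W} for $p > 2$, and Lewis \cite{Le} for $1 < p < 2$, constructed a bounded periodic $p$-harmonic function, continuous up to the boundary, which tends to $0$ as $r \to \infty$ and has nonzero mean on $r = 0$. See also the introduction of \cite{ALV}. The convergence is uniform by periodicity and interior estimates. The mean on $r = r_0$ is nonzero for small $r_0 > 0$. Critical points of nonconstant $p$-harmonic functions in the plane are isolated (see \cite{BI}, \cite{AlSi}), so we may choose $r_0$ so that this line contains none of them. The function is then smooth near the line. Translate by $r_0$ and multiply by a constant.
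\end{proof}

The next lemma will identify blow-up limits.

\begin{lemma} \label{lemma_halfspace}
Let $c \in \mR$. If $W$ is bounded and continuous on $\{y_n \geq 0\} \subseteq \mR^n$, is $p$-harmonic for $y_n > 0$, and equals $cP(y_1)$ when $y_n = 0$, then $W(y) = c\Phi(y_1,y_n)$.
\end{lemma}
\begin{proof}
Let $K$ be a bound for $\abs{W}$ and $\abs{c\Phi}$, and let $\mathcal{S}$ be the set of all functions that satisfy the hypotheses and are bounded by $K$ in absolute value. We show that $\mathcal{S}$ has only one element.

Let $W_R$ be $p$-harmonic in the upper half of $B(0,R)$ with boundary values
$$
\min\{K,\ cP(y_1) + 2K(\abs{y} - R + 1)_+\}.
$$
These values equal $K$ on the spherical part of the boundary and are at least $cP(y_1)$ on the flat part. By the comparison principle, $\abs{W_R} \leq K$ and $W_R$ dominates every element of $\mathcal{S}$. By Lemma \ref{lemma_compactness}, a subsequence of $(W_R)$ converges as $R \to \infty$ to some $W^+ \in \mathcal{S}$. Thus $W^+$ is the largest element of $\mathcal{S}$, and so it is invariant under all translations that preserve $\mathcal{S}$. It follows that $W^+$ depends only on $(y_1,y_n)$ and has period $1$ in $y_1$. The same is true of the smallest element $W^-$.

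We now integrate over one period in the $(y_1,y_n)$ plane. Let $\delta > 0$, and let $\zeta \geq 0$ be a cutoff function with $\zeta = 1$ on $[0,1]$ and $\zeta = 0$ on $[2,\infty)$. The function $(W^+ - W^- - \delta)_+ \,\zeta(y_n/R)$ vanishes near $y_n = 0$, so it is a test function for both equations. Caccioppoli's inequality gives $\int_{R < y_n < 2R} \abs{\nabla W^\pm}^p \lesssim R^{1-p}$. Hence by H\"older's inequality
\begin{multline*}
\int_{\{W^+ - W^- > \delta,\ y_n < R\}} (J_0(\nabla W^+) - J_0(\nabla W^-)) \cdot \nabla (W^+ - W^-) \\
 \lesssim \frac{1}{R} \int_{R < y_n < 2R} (\abs{\nabla W^+}^{p-1} + \abs{\nabla W^-}^{p-1}) \lesssim R^{1-p}.
\end{multline*}
Letting $R \to \infty$ and using \eqref{ineq_monotone}, we find that $(W^+ - W^- - \delta)_+$ is constant, and therefore zero. Since $\delta$ was arbitrary, $W^+ = W^-$.
\end{proof}

For the rest of this section, fix a positive H\"older continuous $\gamma$ and a function $f$ which is regular for $\gamma$. By Lemma \ref{lemma_smooth}, the map $F \mapsto u_F$ is smooth from a ball centered at $f$ in $C^{1,\beta}(\bd)$ into $C^{1,\beta}(\cl)$, for some $\beta > 0$. Shrink the ball so that on it the map and its derivative are bounded and $\kappa + \abs{\nabla u_F} \geq c > 0$. Let $\mathcal{U}$ be the concentric ball of half the radius. For $F \in \mathcal{U}$ put
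$$
A_F = \gamma \,DJ(\nabla u_F).
$$
This matrix is symmetric and uniformly elliptic. Let $L_F$ be the DN map of the linear equation $\mdiv(A_F \nabla v) = 0$, and write $L = L_f$.

Fix also $\chi \in C^\infty(\bd)$ and a unit vector $e$ which is not normal to $\bd$ at any point of $\supp \chi$. For $h > 0$ define
\begin{equation} \label{b_definition}
b_h(x) = h \,\chi(x) P(e \cdot x/h), \qquad x \in \bd.
\end{equation}
Finally, fix $\psi \in C^\infty(\bd)$ with $\psi \geq 0$ and $\supp \psi \cap \supp \chi = \emptyset$. We are interested in the normalized response
$$
G(F,h,t) = \frac{\pair{\Lambda(F + t b_h) - \Lambda(F)}{\psi}}{th}, \qquad F \in \mathcal{U}, \quad t > 0.
$$
At small amplitude, the response is that of the averaged voltage.

\begin{lemma} \label{lemma_small}
There is a constant $C$ such that for $0 < t \leq 1$,
$$
\limsup_{h \to 0,\ F \to f} \abs{G(F,h,t) - \pair{L\chi}{\psi}} \leq Ct.
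$$
\end{lemma}
\begin{proof}
Write $U = u_{F + t b_h}$ and $w = U - u_F$, and let $\omega(s) = (1+s)^{p-2} s$. The function $\omega$ is increasing. Since $\kappa + \abs{\nabla u_F} \sim 1$, we have $\kappa + \abs{\nabla u_F} + \abs{\nabla U} \sim 1 + \abs{\nabla w}$.

Extend $b_h$ to a function $\tilde{b}_h$ with $\abs{\nabla \tilde{b}_h} \lesssim 1$ which is supported within distance $h$ of $\bd$. Testing the equations for $U$ and $u_F$ with $w - t\tilde{b}_h$, and using \eqref{ineq_lipschitz} and \eqref{ineq_monotone}, gives
$$
\int_\Omega \omega(\abs{\nabla w}) \abs{\nabla w} \,dx \lesssim \int_\Omega \omega(\abs{\nabla w}) \,t \abs{\nabla \tilde{b}_h} \,dx.
$$
For any $\delta > 0$ we have $\omega(s) r \leq \delta \,\omega(s) s + \omega(r/\delta) r$. Choosing $\delta$ small and absorbing the first term, we obtain
\begin{equation} \label{energy_small}
\int_\Omega \omega(\abs{\nabla w}) \abs{\nabla w} \,dx \lesssim t^2 h.
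\end{equation}

Consider the remainder
$$
R = J(\nabla U) - J(\nabla u_F) - DJ(\nabla u_F) \nabla w.
$$
Where $\abs{\nabla w}$ is small, Taylor's formula gives $\abs{R} \lesssim \abs{\nabla w}^2$. Elsewhere $\abs{R} \lesssim \omega(\abs{\nabla w}) + \abs{\nabla w}$. In both cases $\abs{R} \lesssim \omega(\abs{\nabla w}) \abs{\nabla w}$.

Let $v_F \in C^{1,\beta}(\cl)$ solve $\mdiv(A_F \nabla v_F) = 0$ with boundary values $\psi$. Using $v_F$ as the extension of $\psi$ in \eqref{dn_definition}, and noting that $w$ has boundary values $t b_h$, we get
\begin{align*}
th \,G(F,h,t) &= \int_\Omega A_F \nabla w \cdot \nabla v_F \,dx + \int_\Omega \gamma R \cdot \nabla v_F \,dx \\
 &= th \int_{\bd} \chi \,P(e \cdot x/h) \,A_F \nabla v_F \cdot \nu \,dS + O(t^2 h)
\end{align*}
by \eqref{energy_small}. As $F \to f$, the function $A_F \nabla v_F \cdot \nu$ converges uniformly to $L\psi$ by Lemma \ref{lemma_smooth}. The tangential gradient of $e \cdot x$ does not vanish on $\supp \chi$, and $P$ has mean $1$, so $\chi P(e \cdot x/h) \to \chi$ weakly in $L^2(\bd)$ as $h \to 0$. The boundary integral therefore tends to $\pair{L\psi}{\chi} = \pair{L\chi}{\psi}$.
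\end{proof}

At large amplitude, the normalized response disappears.

\begin{lemma} \label{lemma_large}
We have
$$
\lim_{t \to \infty} \ \limsup_{h \to 0} \ \sup_{F \in \mathcal{U}} \abs{G(F,h,t)} = 0.
$$
\end{lemma}
\begin{proof}
Choose a compact neighborhood $N$ of $\supp \chi$ in $\bd$, and a smooth function $0 \leq \tilde{\chi} \leq 1$ with $\tilde{\chi} = 1$ on $N$ and $\supp \tilde{\chi} \cap \supp \psi = \emptyset$. For $z \in \bd$ let $e_z$ be the tangential part of $e$ at $z$, so that $\abs{e_z} \geq c_0 > 0$ on $\supp \chi$. Given $\eta > 0$, choose $H$ so that
\begin{equation} \label{H_choice}
\norm{\chi}_{L^\infty} \abs{\Phi(s,r)} \leq \eta/4 \quad \text{for } r \geq c_0 H,
\end{equation}
and consider the boundary layer
$$
S_h = \{ z - r\nu(z) \,;\, z \in N, \ 0 \leq r \leq Hh \}.
$$
Write $U = u_{F + t b_h}$. We claim that there are $t_0$ and $h_0$ such that
\begin{equation} \label{layer_claim}
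\abs{U - u_F} \leq \frac{\eta t h}{2} \quad \text{on } \Omega \cap \partial S_h
\end{equation}
whenever $t \geq t_0$, $h \leq h_0$ and $F \in \mathcal{U}$.

Suppose not. Then \eqref{layer_claim} fails for some $t_j \to \infty$, $h_j \to 0$ and $F_j \in \mathcal{U}$, at points $x_j = z_j - r_j h_j \nu(z_j)$. Here $z_j \in N$, $r_j \leq H$, and either $r_j = H$ or $z_j$ lies on the relative boundary of $N$. Passing to a subsequence, we may assume that $z_j \to z$, that $r_j \to r$, and that $e \cdot z_j/h_j \to s_0$ modulo $1$. Then either $r = H$ or $\chi(z) = 0$. Let $U_j$ be the corresponding solutions, and define
$$
W_j(y) = \frac{U_j(z_j + h_j y) - u_{F_j}(z_j)}{t_j h_j}, \qquad y \in h_j^{-1}(\cl - z_j).
$$
Since $J_\kappa(t\xi) = t^{p-1} J_{\kappa/t}(\xi)$, these functions solve
$$
\mdiv\big(\gamma(z_j + h_j y) \,J_{\kappa/t_j}(\nabla W_j)\big) = 0.
$$
The functions $u_{F_j}$ are uniformly Lipschitz, so
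\begin{equation} \label{Wj_formula}
W_j(y) = \frac{(U_j - u_{F_j})(z_j + h_j y)}{t_j h_j} + O(\abs{y}/t_j).
\end{equation}
By the comparison principle, the first term on the right is bounded in absolute value by $\norm{\chi}_{L^\infty} \norm{P}_{L^\infty}$. On the boundary it equals $\chi(z_j + h_j y) P(e \cdot z_j/h_j + e \cdot y)$, and the boundary values of $W_j$ are uniformly Lipschitz.

By Lemma \ref{lemma_compactness}, a subsequence of $(W_j)$ converges, locally uniformly up to the boundary, to a $p$-harmonic function $W$ in the half-space $\{y \cdot \nu(z) < 0\}$. The limit is bounded, and its boundary values are $\chi(z) P(s_0 + e_z \cdot y)$. We apply Lemma \ref{lemma_halfspace} after a rigid motion and a dilation. If $\chi(z) = 0$, it gives $W = 0$. Otherwise it gives
$$
W(y) = \chi(z) \,\Phi\big(s_0 + e_z \cdot y, \ -\abs{e_z} \,y \cdot \nu(z)\big).
$$
In both cases $\abs{W(-r\nu(z))} \leq \eta/4$, by \eqref{H_choice}. In view of \eqref{Wj_formula} this contradicts the choice of $x_j$, and the claim is proved.

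Now fix $t \geq t_0$, and let $h$ be so small that $F^\pm = F \pm \eta t h \tilde{\chi}$ lies in the ball on which the solution map is smooth, for all $F \in \mathcal{U}$. The solutions $u^\pm = u_{F^\pm}$ satisfy
\begin{equation} \label{barrier_C1}
\norm{u^\pm - u_F}_{C^1(\cl)} \leq C \eta t h,
\end{equation}
with $C$ independent of $\eta$, $t$, $h$ and $F$. Since $u^\pm - u_F = \pm \eta t h$ on $N$, for small $h$ we have
$$
\pm(u^\pm - u_F) \geq \eta t h (1 - CHh) \geq \frac{\eta t h}{2} \quad \text{in } S_h.
$$
Together with \eqref{layer_claim}, this gives $u^- \leq U \leq u^+$ on $\Omega \cap \partial S_h$. The same inequalities hold on the rest of the boundary of $\Omega \setminus S_h$, where $b_h = 0$. By the comparison principle they hold throughout $\Omega \setminus S_h$.

The three functions $u^-$, $U$, $u^+$ have the same boundary values near $\supp \psi$. Lemma \ref{lemma_flux} therefore yields
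$$
\pair{\Lambda(F^+)}{\psi} \leq \pair{\Lambda(F + t b_h)}{\psi} \leq \pair{\Lambda(F^-)}{\psi}.
$$
By \eqref{barrier_C1}, both outer terms are within $C \eta t h$ of $\pair{\Lambda(F)}{\psi}$. Thus $\abs{G(F,h,t)} \leq C\eta$ for $t \geq t_0$ and all sufficiently small $h$, uniformly in $F \in \mathcal{U}$.
\end{proof}

\section{Recovery of the linearized map} \label{section_linearized}

Let $\Gamma \subseteq \bd$ be nonempty and open. Choose a countable base for the topology of $\Gamma$ such that for each of its members $O$, some unit vector $e$ is nowhere normal to $\bd$ on $\overline{O}$. For each $O$ choose a countable $C^1$-dense subset of $C^\infty_c(O)$, and let $\mathcal{X}$ be the union of these subsets. We attach to each $\chi \in \mathcal{X}$ a corresponding vector $e$, and write $b_{\chi,h}$ for the function \eqref{b_definition}. By a partition of unity, any $\varphi \in C^\infty_c(\Gamma)$ is a $C^1$ limit of finite sums of elements of $\mathcal{X}$ supported in a prescribed neighborhood of $\supp \varphi$.

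Set
$$
\sigma = \frac{1-\alpha}{2}, \qquad \text{and fix an integer } m > \frac{2}{\sigma}.
$$
For $\chi \in \mathcal{X}$ and $k \geq 1$, let $\mathcal{O}_{\chi,k}$ be the set of $g \in X(\Gamma)$ for which there exist $h \in (0,1/k)$ and $g_0 \in C^\infty_c(\Gamma)$ with
\begin{equation} \label{generic_condition}
\norm{g_0}_{C^2} \leq h^{-\sigma/2}, \qquad \norm{g - g_0 - h^{-\sigma} b_{\chi,h}}_{C^\alpha} < h^k.
\end{equation}
This set is a union of open balls. It is dense, because any $g_0 \in C^\infty_c(\Gamma)$ satisfies the first condition for small $h$, and
$$
\norm{h^{-\sigma} b_{\chi,h}}_{C^\alpha} \lesssim h^{1 - \sigma - \alpha} = h^\sigma \to 0.
$$
By Baire's theorem,
$$
\mathcal{G}(\Gamma) = \bigcap_{\chi \in \mathcal{X}} \ \bigcap_{k \geq 1} \mathcal{O}_{\chi,k}
$$
is a dense $G_\delta$ subset of $X(\Gamma)$. For an explicit element, take a sequence $(\chi_l)$ in which every member of $\mathcal{X}$ occurs infinitely often, and put
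$$
g(x) = \sum_{l=1}^\infty h_l^{1-\sigma} \chi_l(x) P(e_l \cdot x/h_l).
$$
If $h_l$ decreases fast enough, then \eqref{generic_condition} holds with $\chi = \chi_l$, $k = l$, $h = h_l$, and with $g_0$ equal to the sum of the first $l-1$ terms. Since $\mathcal{O}_{\chi,k}$ decreases with $k$, it follows that $g \in \mathcal{G}(\Gamma)$.

Fix $g \in \mathcal{G}(\Gamma)$ and $\chi \in \mathcal{X}$. For each $k$, let $h_k$ and $g_k$ be a choice of $h$ and $g_0$ in \eqref{generic_condition}. These choices do not involve the conductivity. For $T \geq 1$ define
$$
\lambda_j(T) = \prod_{\substack{1 \leq i \leq m-1 \\ i \neq j}} \frac{T^{-2} - i}{j - i}, \qquad 1 \leq j \leq m-1.
$$
These numbers are bounded independently of $T$. By Lagrange's interpolation formula,
\begin{equation} \label{lagrange}
q(1/T) = \sum_{j=1}^{m-1} \lambda_j(T) \,q(jT)
\end{equation}
for every polynomial $q$ of degree at most $m-2$. The following lemma is the reconstruction formula.

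\begin{lemma} \label{lemma_formula}
Let $\gamma$ be positive and H\"older continuous, and let $f$ be regular for $\gamma$. Let $\psi \in C^\infty(\bd)$ satisfy $\psi \geq 0$ and $\supp \psi \cap \supp \chi = \emptyset$. Define
$$
Q_k(t) = \frac{\pair{\Lambda(f + t h_k^\sigma g) - \Lambda(f)}{\psi}}{t h_k}, \qquad t > 0.
$$
Then
$$
\lim_{T \to \infty} \ \limsup_{k \to \infty} \ \Big\lvert Q_k(1/T) - \sum_{j=1}^{m-1} \lambda_j(T) Q_k(jT) - \pair{L\chi}{\psi} \Big\rvert = 0.
$$
\end{lemma}
\begin{proof}
Fix $t > 0$ and put $F_k(t) = f + t h_k^\sigma g_k$. By \eqref{generic_condition},
$$
\norm{F_k(t) - f}_{C^2} \leq t h_k^{\sigma/2}, \qquad \norm{f + t h_k^\sigma g - F_k(t) - t b_{\chi,h_k}}_{C^\alpha} \leq t h_k^k.
$$
In particular $F_k(t) \in \mathcal{U}$ for large $k$. Since $C^\alpha(\bd)$ embeds in the trace space, the second bound and the H\"older continuity \eqref{dn_holder} of the DN map imply
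\begin{align*}
\pair{\Lambda(f + t h_k^\sigma g)}{\psi} &= \pair{\Lambda(F_k(t) + t b_{\chi,h_k})}{\psi} + O(h_k^{k\vartheta}) \\
 &= \pair{\Lambda(F_k(t))}{\psi} + t h_k \,G(F_k(t),h_k,t) + o(h_k).
\end{align*}

By Lemma \ref{lemma_smooth}, the function $F \mapsto \pair{\Lambda(F)}{\psi}$ is smooth near $f$ in $C^{1,\beta}(\bd)$. We expand it at $f$ to order $m-1$ in the direction $h_k^\sigma g_k$. This gives
$$
\pair{\Lambda(F_k(t))}{\psi} = \pair{\Lambda(f)}{\psi} + t h_k \,q_k(t) + O(h_k^{m\sigma/2}),
$$
where $q_k$ is a polynomial of degree at most $m-2$. Its coefficients may be large, but they do not depend on $t$. Since $m\sigma/2 > 1$, we conclude that for each fixed $t$,
$$
Q_k(t) = q_k(t) + G(F_k(t),h_k,t) + o(1) \quad \text{as } k \to \infty.
$$
In the combination $Q_k(1/T) - \sum_j \lambda_j(T) Q_k(jT)$, the polynomial $q_k$ cancels by \eqref{lagrange}. It remains to apply Lemma \ref{lemma_small} with $t = 1/T$ and Lemma \ref{lemma_large} with $t = jT$.
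\end{proof}

The formula gives $\pair{L\chi}{\psi}$ only for disjoint supports. The next lemma shows that nothing is missing. Let $\Psi(\Gamma)$ be the set of nonnegative $\psi \in C^\infty(\bd)$ such that $\psi - c \in C^\infty_c(\Gamma)$ for some constant $c$.

\begin{lemma} \label{lemma_locality}
Let $B$ be a bounded symmetric bilinear form on $H^{1/2}(\bd)$ with $B(\,\cdot\,,1) = 0$. Suppose that $B(\chi,\psi) = 0$ whenever $\chi \in \mathcal{X}$ and $\psi \in \Psi(\Gamma)$ have disjoint supports. Then $B = 0$ on $C^\infty_c(\Gamma) \times C^\infty_c(\Gamma)$.
\end{lemma}
\begin{proof}
By approximation in $H^{1/2}$, we have $B(\chi,\psi) = 0$ for all Lipschitz functions with disjoint supports such that $\chi$ is compactly supported in $\Gamma$, and $\psi$ is nonnegative and constant outside a compact subset of $\Gamma$.

Let $\varphi \in C^\infty_c(\Gamma)$ be nonnegative, and let $\delta > 0$. We write $\varphi$ as the finite sum of the functions
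$$
\varphi_j = \min\{(\varphi - j\delta)_+,\ \delta\}, \qquad j \geq 0.
$$
If $i \geq j+2$, then $\varphi_i$ and $\delta - \varphi_j$ have disjoint supports, and so $B(\varphi_i,\varphi_j) = -B(\varphi_i, \delta - \varphi_j) = 0$. Since $B$ annihilates constants, it is bounded in terms of the $H^{1/2}$ seminorm. Hence
$$
\abs{B(\varphi,\varphi)} \lesssim \sum_j \iint_{\bd \times \bd} \frac{\abs{\varphi_j(x) - \varphi_j(y)}^2}{\abs{x-y}^n} \,dS(x) \,dS(y).
$$
Each difference $\abs{\varphi_j(x) - \varphi_j(y)}$ is at most $\delta$, and their sum is $\abs{\varphi(x) - \varphi(y)}$. Therefore
$$
\sum_j \abs{\varphi_j(x) - \varphi_j(y)}^2 \leq \min\{\delta, \abs{\varphi(x) - \varphi(y)}\} \,\abs{\varphi(x) - \varphi(y)}.
$$
Letting $\delta \to 0$, we obtain $B(\varphi,\varphi) = 0$ by dominated convergence. By polarization $B$ vanishes on pairs of nonnegative test functions, and these functions span $C^\infty_c(\Gamma)$.
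\end{proof}

We can now prove the result from which the theorems follow.

\begin{prop} \label{prop_main}
Let $n \geq 2$, $\kappa \geq 0$ and $g \in \mathcal{G}(\Gamma)$. Let $\gamma_1, \gamma_2$ be positive H\"older continuous functions on $\cl$, and let $f$ be regular for both. Denote by $u_j$ the solution for $\gamma_j$ with boundary values $f$, and by $L_j$ the DN map of the matrix $A_j = \gamma_j DJ(\nabla u_j)$. If
$$
\Lambda_{\gamma_1}(f + \eps g) = \Lambda_{\gamma_2}(f + \eps g) \quad \text{on } \Gamma
$$
for all small $\eps \geq 0$, then $\pair{L_1 \varphi}{\psi} = \pair{L_2 \varphi}{\psi}$ for all $\varphi, \psi \in C^\infty_c(\Gamma)$.
\end{prop}
\begin{proof}
Since $\pair{\Lambda_{\gamma_j}(F)}{1} = 0$ for every $F$, the two currents agree when tested with any $\psi \in \Psi(\Gamma)$. Let $\chi \in \mathcal{X}$ and $\psi \in \Psi(\Gamma)$ have disjoint supports. For each fixed $t$, the numbers $Q_k(t)$ are the same for the two conductivities when $k$ is large. Lemma \ref{lemma_formula} gives $\pair{L_1 \chi}{\psi} = \pair{L_2 \chi}{\psi}$. Now apply Lemma \ref{lemma_locality} to the form of $L_1 - L_2$.
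\end{proof}

\section{Interior uniqueness} \label{section_interior}

It remains to combine Proposition \ref{prop_main} with uniqueness theorems for linear equations. We start with the nondegenerate case, where the linearized equation is isotropic.

\begin{proof}[Proof of Theorem \ref{thm_kappa}]
Since $\kappa > 0$, the function $f = 0$ is regular for every conductivity, and $A_j = \kappa^{p-2} \gamma_j I$. By Proposition \ref{prop_main}, the equations $\mdiv(\gamma_j \nabla v) = 0$ have the same DN map. This map determines a positive Lipschitz conductivity, by \cite{BU} if $n = 2$ and by \cite{CR} if $n \geq 3$. For the last statement we use \cite[Corollary 1.3]{OAI}: when $n \geq 3$, a smooth positive scalar conductivity is determined by voltages supported in $\Gamma$ and currents measured on $\Gamma$.
\end{proof}

The same proof works in any class of H\"older continuous conductivities where the linear problem has uniqueness. By \cite{CJLT}, this includes $C^{s}(\cl)$ for $s > \sqrt{3} - 1$ when $n \geq 3$.

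From now on $\kappa = 0$. In the notation of Proposition \ref{prop_main},
$$
A_j = \rho_j \Big( I + (p-2) \frac{\nabla u_j \otimes \nabla u_j}{\abs{\nabla u_j}^2} \Big), \qquad \rho_j = \gamma_j \abs{\nabla u_j}^{p-2}.
$$
Thus $A_j \nabla u_j = (p-1) \rho_j \nabla u_j$, and $u_j$ itself solves $\mdiv(A_j \nabla u_j) = 0$. The linear theory determines $A_j$ up to a change of variables $\Theta$, acting by
$$
\Theta_* A = \frac{D\Theta \,A \,D\Theta^t}{\abs{\det D\Theta}} \circ \Theta^{-1}.
$$
The following lemma, a short form of an argument in \cite{CF} and \cite{LL}, removes this ambiguity.

\begin{lemma} \label{lemma_gauge}
Let $\Theta: \Omega \to \Omega$ be a diffeomorphism or a quasiconformal map with $A_2 = \Theta_* A_1$ and $u_1 = u_2 \circ \Theta$. Then $D\Theta \,D\Theta^t$ is a multiple of the identity almost everywhere. If $\Theta$ is the identity map, then $\gamma_1 = \gamma_2$.
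\end{lemma}
\begin{proof}
A direct computation gives
$$
\rho_j I = A_j - \frac{p-2}{p-1} \,\frac{(A_j \nabla u_j) \otimes (A_j \nabla u_j)}{A_j \nabla u_j \cdot \nabla u_j}.
$$
By the chain rule, $\Theta_*$ takes the right hand side for $j = 1$ to the right hand side for $j = 2$. Hence $\Theta_*(\rho_1 I) = \rho_2 I$, which proves the first claim. If $\Theta$ is the identity, then $\rho_1 = \rho_2$ and $\abs{\nabla u_1} = \abs{\nabla u_2} > 0$, so $\gamma_1 = \gamma_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_plane}]
We first check that $f$ is regular for every positive Lipschitz $\gamma$. The solution $u_f$ belongs to $C^1(\cl)$. The curve $\bd$ splits into two arcs on which $f$ is monotone, so $u_f$ has no critical points in $\Omega$ by the theorem of Alessandrini and Sigalotti \cite[Theorem 5.1]{AlSi}. On $\bd$, the tangential derivative vanishes only at the maximum and at the minimum of $f$. At these two points $\partial_\nu u_f \neq 0$ by the strong maximum principle and Hopf's boundary lemma. The usual barrier $e^{-a\abs{x-y}^2}$ applies, since for Lipschitz $\gamma$ it is a subsolution in an annulus centered at $y$ when $a$ is large.

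Proposition \ref{prop_main} now gives $L_1 = L_2$. Astala, Lassas and P\"aiv\"arinta \cite{ALP} proved that if two bounded, symmetric, uniformly elliptic matrices in a simply connected planar domain have the same DN map, then they differ by a quasiconformal self-map of the domain which is the identity on the boundary. Let $\Theta$ be such a map with $A_2 = \Theta_* A_1$. Both $u_1$ and $u_2 \circ \Theta$ solve $\mdiv(A_1 \nabla v) = 0$ with boundary values $f$, so they are equal. By Lemma \ref{lemma_gauge}, $\Theta$ is conformal. Its components are then harmonic and agree with the coordinate functions on $\bd$. Thus $\Theta$ is the identity, and $\gamma_1 = \gamma_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_two}]
Since $\nabla u_j \neq 0$ on $\cl$, Schauder theory shows that $u_j$ and $A_j$ are smooth on $\cl$. By Proposition \ref{prop_main}, the forms of $L_1$ and $L_2$ agree on $C^\infty_c(\Gamma)$. After shrinking $\Gamma$ we may assume that it is a proper subset of $\bd$.

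As $n \geq 3$, the form of $L_j$ is the Dirichlet energy form of the Riemannian metric $(\det A_j)^{1/(n-2)} A_j^{-1}$. By \cite[Theorem 1.1]{OAI}, if two smooth metrics on a compact connected manifold of dimension at least three have the same energy form on functions supported in a nonempty proper open part of the boundary, then they are isometric by a diffeomorphism which fixes that part pointwise. We obtain a diffeomorphism $\Theta$ of $\cl$ with $\Theta|_\Gamma = \mathrm{Id}$ and $A_2 = \Theta_* A_1$.

The functions $u_1$ and $u_2 \circ \Theta$ both solve $\mdiv(A_1 \nabla v) = 0$. On $\Gamma$ they both equal $f$, and their conormal derivatives are $(p-1) \Lambda_{\gamma_1}(f)$ and $(p-1) \Lambda_{\gamma_2}(f)$, which agree there. By unique continuation, $u_1 = u_2 \circ \Theta$ in $\Omega$. Lemma \ref{lemma_gauge} and Liouville's theorem show that $\Theta$ is a M\"obius transformation. A M\"obius transformation that fixes a piece of a hypersurface pointwise, and does not exchange its two sides, is the identity. Hence $\gamma_1 = \gamma_2$.
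\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_higher}]
We use two results of \cite{QXZZ}. First, every positive smooth conductivity admits a regular $f$ \cite[Proposition 2.1]{QXZZ}. Second, the full DN map determines a positive smooth conductivity \cite[Theorem 1.1]{QXZZ}. Replacing $\mathcal{K}$ by its closure, we may assume that it is compact in $C^\infty(\cl)$.

By Lemma \ref{lemma_smooth}, regularity is preserved under small perturbations of $f$ in $C^\infty$ and of $\gamma$ in $C^1$. So each $\gamma \in \mathcal{K}$ has a $C^1$ neighborhood on which a single element of $\bigcup_N V_N$ is regular. Choose a finite subcover of $\mathcal{K}$, and let $\delta > 0$ be a Lebesgue number for it. Then for all large $N$ the following holds:
\begin{enumerate}
\item[(a)] if $\gamma_1, \gamma_2 \in \mathcal{K}$ and $\norm{\gamma_1 - \gamma_2}_{C^1} < \delta$, then some $f \in V_N$ is regular for both.
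\end{enumerate}

The pairs in $\mathcal{K} \times \mathcal{K}$ with $\norm{\gamma_1 - \gamma_2}_{C^1} \geq \delta$ form a compact set. For each such pair the DN maps are different. By density and \eqref{dn_holder}, they differ at some element of $\bigcup_N V_N$, and they still differ at this element for all nearby pairs. By compactness, for all large $N$:
\begin{enumerate}
\item[(b)] if $\gamma_1, \gamma_2 \in \mathcal{K}$ and $\norm{\gamma_1 - \gamma_2}_{C^1} \geq \delta$, then $\Lambda_{\gamma_1}|_{V_N} \neq \Lambda_{\gamma_2}|_{V_N}$.
\end{enumerate}

Suppose that $\Lambda_{\gamma_1} = \Lambda_{\gamma_2}$ on $V_N + \mR g$. By (b) and (a), some $f \in V_N$ is regular for both conductivities. The DN maps agree on the line $f + \mR g$, and Theorem \ref{thm_two} gives $\gamma_1 = \gamma_2$.
\end{proof}

\begin{rem}
The second pattern cannot be omitted from Theorem \ref{thm_two}. Take $f = x_1$, and assume that $\Omega$ contains a closed cube $Q$ centered at the origin with sides parallel to the axes. Let $\varphi \neq 0$ be smooth, supported in the interior of $Q$, and odd in $x_1$, with $\abs{\partial_1 \varphi} < 1$. Put $u = x_1 + \varphi$. The integral curves of $\nabla u$ are graphs over the $x_1$ axis, symmetric about $\{x_1 = 0\}$. Solve $\mdiv(\rho \nabla u) = 0$ along these curves, starting with $\rho = 1$ to the left of $Q$. The derivative of $\log \rho$ with respect to $x_1$ along a curve is $-\Delta u/\partial_1 u$, which is odd. Hence $\rho = 1$ outside $Q$. The smooth conductivity $\gamma = \rho \abs{\nabla u}^{2-p}$ is not identically $1$, because $u \neq x_1$. Nevertheless $\Lambda_\gamma(t x_1) = \Lambda_1(t x_1)$ for all $t \in \mR$.
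\end{rem}

\appendix

\section{The forward problem} \label{section_appendix}

For $\xi \neq \zeta$ in $\mR^n$, we have the standard inequalities
\begin{gather}
\abs{J(\xi) - J(\zeta)} \lesssim (\kappa + \abs{\xi} + \abs{\zeta})^{p-2} \abs{\xi - \zeta}, \label{ineq_lipschitz} \\
(J(\xi) - J(\zeta)) \cdot (\xi - \zeta) \sim (\kappa + \abs{\xi} + \abs{\zeta})^{p-2} \abs{\xi - \zeta}^2. \label{ineq_monotone}
\end{gather}
Let $\gamma \in C(\cl)$ be positive. For $F$ in the trace space $Y = W^{1-1/p,p}(\bd)$, minimizing the energy gives a unique solution $u_F \in W^{1,p}(\Omega)$, which is continuous on $\cl$ if $F$ is continuous. The DN map $\Lambda_\gamma: Y \to Y'$ is defined by
\begin{equation} \label{dn_definition}
\pair{\Lambda_\gamma(F)}{\psi} = \int_\Omega \gamma J(\nabla u_F) \cdot \nabla \tilde{\psi} \,dx,
\end{equation}
where $\tilde{\psi} \in W^{1,p}(\Omega)$ is any extension of $\psi$. Two currents agree on $\Gamma$ if they agree on all $\psi \in C^\infty_c(\Gamma)$. Solutions obey the comparison principle in any open subset of $\Omega$, as one sees by testing with $(u - v - \delta)_+$ and using \eqref{ineq_monotone}; see also \cite{HKM}.

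If $F, F'$ stay in a bounded subset of $Y$, and $\gamma, \gamma'$ stay between two positive constants, then
\begin{equation} \label{dn_holder}
\norm{\Lambda_\gamma(F) - \Lambda_{\gamma'}(F')}_{Y'} \leq C \big( \norm{F - F'}_Y + \norm{\gamma - \gamma'}_{L^\infty} \big)^\vartheta
\end{equation}
for some $\vartheta = \vartheta(p) > 0$. Indeed, let $u, u'$ be the two solutions, and test both equations with $u - u'$ minus an extension of $F - F'$. By \eqref{ineq_monotone} and H\"older's inequality, $\norm{\nabla(u - u')}_{L^p}^{\max\{p,2\}}$ is bounded by a constant times the expression in parentheses. Then use \eqref{ineq_lipschitz}.

We have used three further facts. The first is a comparison principle for currents.

\begin{lemma} \label{lemma_flux}
Let $u, v \in W^{1,p}(\Omega) \cap C(\cl)$ be solutions, and let $\psi \in C^\infty(\bd)$ be nonnegative. Suppose that in a neighborhood of $\supp \psi$ we have $u \geq v$ in $\Omega$ and $u = v$ on $\bd$. Then $\pair{\Lambda(u|_{\bd})}{\psi} \leq \pair{\Lambda(v|_{\bd})}{\psi}$.
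\end{lemma}
\begin{proof}
Choose a smooth extension $\tilde{\psi} \geq 0$ supported in this neighborhood. Let $\theta_\delta = \min\{1, (u-v)_+/\delta\}$, so that $\theta_\delta \tilde{\psi} \in W^{1,p}_0(\Omega)$. Test both equations with this function and subtract. The term containing $\nabla \theta_\delta$ is nonnegative by \eqref{ineq_monotone}, and so
$$
\int_\Omega \theta_\delta \,\gamma (J(\nabla u) - J(\nabla v)) \cdot \nabla \tilde{\psi} \,dx \leq 0.
$$
Let $\delta \to 0$, and recall that $\nabla u = \nabla v$ almost everywhere on $\{u = v\}$.
\end{proof}

The second is the compactness used in the blow-up arguments.

\begin{lemma} \label{lemma_compactness}
Let $D_j$ be open sets which converge locally in $C^1$ to a half-space $D$. Let $a_j$ converge locally uniformly to a positive constant, and let $\kappa_j \to 0$. Suppose that the functions $W_j$ solve $\mdiv(a_j J_{\kappa_j}(\nabla W_j)) = 0$ in $D_j$, are locally uniformly bounded, and have locally uniformly Lipschitz boundary values. Then a subsequence converges, locally uniformly up to the boundary, to a function $W \in C(\overline{D})$ which is $p$-harmonic in $D$.
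\end{lemma}
\begin{proof}
The equations satisfy uniform structure conditions. Hence the $W_j$ are locally uniformly H\"older continuous up to the boundary \cite[Chapter 4]{LU}, and they are bounded in $W^{1,p}_{\mathrm{loc}}(D)$ by Caccioppoli's inequality. Pass to a subsequence which converges locally uniformly, and weakly in $W^{1,p}_{\mathrm{loc}}(D)$, to $W$. Testing with $\zeta(W_j - W)$, where $\zeta \in C^\infty_c(D)$ is nonnegative, gives
$$
\int \zeta a_j (J_{\kappa_j}(\nabla W_j) - J_{\kappa_j}(\nabla W)) \cdot \nabla(W_j - W) \,dy \to 0.
$$
By \eqref{ineq_monotone}, $\nabla W_j \to \nabla W$ locally in measure, and we may pass to the limit in the equation.
\end{proof}

The third is smooth dependence on the data. If $\gamma$ is H\"older continuous and $f$ is smooth, then $u_f \in C^{1,\beta}(\cl)$ for some $\beta > 0$ by \cite{Li}. We take $\beta \in (0,1)$ so small that also $\gamma \in C^\beta(\cl)$.

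\begin{lemma} \label{lemma_smooth}
Let $f$ be regular for $\gamma$. On a neighborhood of $(\gamma,f)$ in $C^\beta(\cl) \times C^{1,\beta}(\bd)$, the solution $u$ is a $C^\infty$ function of the conductivity and of the boundary values, with values in $C^{1,\beta}(\cl)$, and $\kappa + \abs{\nabla u} \geq c > 0$. The derivative of $F \mapsto u_F$ in the direction $\psi$ is the solution of $\mdiv(A_F \nabla v) = 0$ with boundary values $\psi$.
\end{lemma}
\begin{proof}
Let $E: C^{1,\beta}(\bd) \to C^{1,\beta}(\cl)$ be a bounded extension operator, and let $Z$ be the space of functions in $C^{1,\beta}(\cl)$ that vanish on $\bd$. For a $C^\beta$ vector field $V$, let $\mathcal{D}V \in Z$ solve $\Delta(\mathcal{D}V) = \mdiv \,V$. Since $J$ is smooth near the range of $\nabla u_f$, the map
$$
(\gamma',F,w) \mapsto \mathcal{D}\big(\gamma' J(\nabla(EF + w))\big) \in Z
$$
is smooth near $(\gamma, f, u_f - Ef)$. Its derivative in $w$ at this point is $z \mapsto \mathcal{D}(A_f \nabla z)$, which is an isomorphism of $Z$ by the Schauder theory for divergence form equations \cite[Theorem 8.34]{GT}. The result follows from the implicit function theorem and the uniqueness of weak solutions.
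\end{proof}

\begin{thebibliography}{QXZZ}

\bibitem[ALV]{ALV} M.~Akman, J.~Lewis, A.~Vogel, \textit{On a theorem of Wolff revisited}, J. Anal. Math. \textbf{146} (2022), 487--530.

\bibitem[AlSa]{AlSa} G.~S.~Alberti, M.~Santacesaria, \textit{Calder\'on's inverse problem with a finite number of measurements}, Forum Math. Sigma \textbf{7} (2019), e35.

\bibitem[AlSi]{AlSi} G.~Alessandrini, M.~Sigalotti, \textit{Geometric properties of solutions to the anisotropic $p$-Laplace equation in dimension two}, Ann. Acad. Sci. Fenn. Math. \textbf{26} (2001), 249--266.

\bibitem[ALP]{ALP} K.~Astala, M.~Lassas, L.~P\"aiv\"arinta, \textit{Calder\'on's inverse problem for anisotropic conductivity in the plane}, Comm. PDE \textbf{30} (2005), 207--224.

\bibitem[AP]{AP} K.~Astala, L.~P\"aiv\"arinta, \textit{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. \textbf{163} (2006), 265--299.

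\bibitem[BI]{BI} B.~Bojarski, T.~Iwaniec, \textit{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. \textbf{19} (1987), 25--38.

\bibitem[Br]{Br} T.~Brander, \textit{Calder\'on problem for the $p$-Laplacian: first order derivative of conductivity on the boundary}, Proc. Amer. Math. Soc. \textbf{144} (2016), 177--189.

\bibitem[BKS]{BKS} T.~Brander, M.~Kar, M.~Salo, \textit{Enclosure method for the $p$-Laplace equation}, Inverse Problems \textbf{31} (2015), 045001.

\bibitem[BU]{BU} R.~M.~Brown, G.~Uhlmann, \textit{Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions}, Comm. PDE \textbf{22} (1997), 1009--1027.

\bibitem[C]{C} A.~P.~Calder\'on, \textit{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasileira de Matem\'atica, Rio de Janeiro, 1980.

\bibitem[CR]{CR} P.~Caro, K.~M.~Rogers, \textit{Global uniqueness for the Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi \textbf{4} (2016), e2.

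\bibitem[CF]{CF} C.~I.~C\^arstea, A.~Feizmohammadi, \textit{Two uniqueness results in the inverse boundary value problem for the weighted $p$-Laplace equation}, arXiv:2405.04123.

\bibitem[CJLT]{CJLT} L.~Chen, Y.~Jiang, H.~Liu, L.~Tao, \textit{Revisiting the borderline between visibility and invisibility in the Calder\'on problem}, arXiv:2612.17170.

\bibitem[CY]{CY} J.~Cheng, M.~Yamamoto, \textit{Identification of convection term in a parabolic equation with a single measurement}, Nonlinear Anal. \textbf{50} (2002), 163--171.

\bibitem[FZ]{FZ} W.~M.~Feldman, Y.~P.~Zhang, \textit{Continuity properties for divergence form boundary data homogenization problems}, Anal. PDE \textbf{12} (2019), 1963--2002.

\bibitem[GT]{GT} D.~Gilbarg, N.~S.~Trudinger, Elliptic partial differential equations of second order. Springer, 2001.

\bibitem[GKS]{GKS} C.-Y.~Guo, M.~Kar, M.~Salo, \textit{Inverse problems for $p$-Laplace type equations under monotonicity assumptions}, arXiv:1602.02591.

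\bibitem[Ha]{Ha} B.~Harrach, \textit{Uniqueness and Lipschitz stability in electrical impedance tomography with finitely many electrodes}, Inverse Problems \textbf{35} (2019), 024005.

\bibitem[HKM]{HKM} J.~Heinonen, T.~Kilpel\"ainen, O.~Martio, Nonlinear potential theory of degenerate elliptic equations. Clarendon Press, Oxford, 1993.

\bibitem[HLO]{HLO} T.~Helin, M.~Lassas, L.~Oksanen, \textit{An inverse problem for the wave equation with one measurement and the pseudorandom source}, Anal. PDE \textbf{5} (2012), 887--912.

\bibitem[LU]{LU} O.~A.~Ladyzhenskaya, N.~N.~Ural'tseva, Linear and quasilinear elliptic equations. Academic Press, 1968.

\bibitem[Le]{Le} J.~L.~Lewis, \textit{Note on a theorem of Wolff}, Holomorphic functions and moduli I, MSRI Publ. \textbf{10}, Springer, 1988, 93--100.

\bibitem[Li]{Li} G.~M.~Lieberman, \textit{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{12} (1988), 1203--1219.

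\bibitem[LL]{LL} C.-L.~Lin, Y.-H.~Lin, \textit{A rigidity result for the weighted $p$-Laplace equation in higher dimensions}, arXiv:2610.05866.

\bibitem[OAI]{OAI} OpenAI, \textit{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, github.com/openai/math.

\bibitem[QXZZ]{QXZZ} D.~Qiu, X.~Xu, Y.~Zhao, T.~Zhou, \textit{On an inverse boundary value problem for the weighted $p$-Laplace equation}, arXiv:2612.07881.

\bibitem[ST]{ST} M.~Salo, L.~Tzou, \textit{Inverse problems for semilinear elliptic PDE with measurements at a single point}, Proc. Amer. Math. Soc. \textbf{151} (2023), 2023--2030.

\bibitem[SZ]{SZ} M.~Salo, X.~Zhong, \textit{An inverse problem for the $p$-Laplacian: boundary determination}, SIAM J. Math. Anal. \textbf{44} (2012), 2474--2495.

\bibitem[SU]{SU} J.~Sylvester, G.~Uhlmann, \textit{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. \textbf{125} (1987), 153--169.

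\bibitem[W]{W} T.~H.~Wolff, \textit{Gap series constructions for the $p$-Laplacian}, J. Anal. Math. \textbf{102} (2007), 371--394.

\end{thebibliography}

\end{document}
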